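\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\xparagraph}[1]{\subsection*{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Eff}{\mathsf{Eff}}
\newcommand{\SUBMEM}{\mathsf{SUBMEM}}

\title{The Undecidability of Subgroup Membership for\\
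$3\times 3$ Matrices over the Gaussian Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No algorithm decides whether a $4\times4$ integer matrix lies in the group
generated by finitely many given ones. The classical proof uses a direct
product of two free groups. Such a product does not fit into dimension three,
where the problem has remained open.

We lift the classical proof to
groups that map onto a product of free groups in a suitable way, but need not
contain one. Certain complex hyperbolic lattices are of this kind.

We show that subgroup membership is undecidable for $3\times3$ matrices of
determinant one over the Gaussian integers and over the Eisenstein integers,
already for a fixed subgroup. For both rings, three is the smallest dimension
in which this happens. We also obtain undecidability for unitary $3\times 3$
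matrices with algebraic entries. The case of $\SL_3(\Z)$ remains open.
\end{abstract}

\section{Introduction}

The subgroup membership problem for matrices asks, given invertible matrices
$g_1,\ldots,g_k$ and $g$, whether $g$ is a product of the $g_j$ and their
inverses. It is one of the oldest algorithmic questions about matrix groups,
and its status depends strongly on the dimension. In dimension two, it is
solvable in polynomial time over $\Z$~\cite{Lohrey21}. It is also decidable in
$\SL_2(\Z[i])$, by a result of Friedl and Wilton on
$3$-manifold groups~\cite{FriedlWilton}. In dimension four, it is undecidable:
Mikhailova~\cite{Mikhailova} proved this for the direct product $F_2\times F_2$
of two free groups, which embeds into $\SL_4(\Z)$ by block diagonal matrices.

Dimension three has resisted both kinds of results. The case of $\SL_3(\Z)$ is
a well-known open problem (see the surveys~\cite{Dong,Lohrey24}), and to our
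knowledge, undecidability was not known for a group of $3\times3$ matrices over
any number field. The usual route is blocked, because $F_2\times F_2$ does not
embed into $\GL_3(\C)$. Paterson's undecidability result for $3\times3$
matrices~\cite{Paterson} relies on singular matrices and says nothing about
groups. A recent theorem of Kazachkov~\cite{Kazachkov} provides a new source of
undecidability, namely the graph groups of all cycles of length at least five.
In order to apply it here, one would need a faithful three-dimensional
representation of such a group over a number field, and we do not know of one.

\xparagraph{Bidirected systems}
We phrase one step of our proof in terms of reachability. A
finite-state system whose transitions are labeled by group elements is
\emph{bidirected} if every transition can be undone. Ganardi, Majumdar, and
Zetzsche~\cite{GMZ} study such systems over graph groups and graph monoids. A
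key idea of their work is that the effects of the runs between two states form
a coset of a \emph{finitely generated} subgroup. They credit this connection to
Stallings graphs and to Lohrey and Steinberg~\cite{LohreySteinberg}, and they
use it to carry Mikhailova's theorem over to bidirected reachability.

The same fact (Lemma~\ref{lem:loops}) appears in our construction of subgroups. We
first describe a subgroup with undecidable membership, with no regard for
generators. We then prove that it is finitely generated, by realizing it with a
finite bidirected system.

\xparagraph{Contribution}
We show that subgroup membership is undecidable in $\SL_3(\Z[i])$ and in
$\SL_3(\Z[\omega])$, where $\omega=e^{2\pi i/3}$. This settles the problem in
dimension three over $\Q(i)$ and over the algebraic numbers. It also completes
the classification for the two rings: Subgroup membership in $\SL_n$ is
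decidable if and only if $n\le2$.

Our subgroups lie in the Picard modular groups, which are lattices in
$\SU(2,1)$. In particular, we obtain complex hyperbolic lattices with
undecidable subgroup membership, in contrast to the lattices acting on real
hyperbolic $3$-space~\cite{FriedlWilton}. In the Picard modular groups, it is
also undecidable whether a given vector lies in a fixed orbit of a fixed
subgroup, and whether finitely many given matrices generate a subgroup of
finite index. Moreover, we find a finitely generated subgroup with undecidable
conjugacy problem. A cocompact example yields undecidability for unitary
$3\times3$ matrices with algebraic entries.

All our examples need non-real entries. We do not settle the problem for
$\SL_3(\Z)$ or $\GL_3(\Q)$.

\xparagraph{Key techniques}
The lattices we use contain neither $F_2\times F_2$ nor the graph group of a
cycle of length at least five. However, they have finite-index subgroups that
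map \emph{onto} $F_2\times F_2$. This alone is of no use, since free groups do
so as well. The preimage of Mikhailova's subgroup certainly has undecidable
membership, but it need not be finitely generated. The well-known construction
of Rips~\cite{Rips} gets around this by building a new group in which the whole
kernel is finitely generated. Our groups are given in advance, so we have no
such control.

Our main new ingredient is a \emph{lifting theorem}. Roughly speaking, it says
that finite generation of the kernel of just \emph{one} of the two coordinates
is enough. We modify the other coordinate, with the help of a finite control,
so that it changes very slowly. An infinite bidirected system for the preimage
can then be simulated by a finite part of itself. This can be viewed as a
non-commutative analogue of an argument of Friedl and
Vidussi~\cite{FriedlVidussi} and of Kropholler and
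Walsh~\cite{KrophollerWalsh}, who combine homomorphisms to $\Z$ in order to
obtain finitely generated kernels.

The groups to which we apply the lifting theorem are due to Deligne and
Mostow~\cite{DM}. The maps we use are their well-known forgetful maps, see for
example Deraux~\cite{Deraux}. M.~Kapovich~\cite{Kapovich} used fibrations of
this kind to show that certain complex hyperbolic lattices are incoherent.

\section{Bidirected Systems over Groups}\label{sec:prelim}

\xparagraph{Algebraic Preliminaries}
By $F_m$, we denote the free group on $x_1,\ldots,x_m$. For an element $p$ of a
free group, $|p|$ is the length of its reduced word. The \emph{diagonal} is the
subgroup $\Delta_m=\{(p,p)\mid p\in F_m\}$ of $F_m\times F_m$.

A group is \emph{large} if one of its finite-index subgroups maps onto $F_2$.
Finite-index subgroups of large groups are large. Moreover, for every $m$, a
large group has a finite-index subgroup that maps onto $F_m$. We will also use
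that free groups are residually finite, and that finite-index subgroups of
finitely generated groups are finitely generated.

\xparagraph{Matrix groups}
Let $\zeta_d=e^{2\pi i/d}$, so that $\Z[\zeta_4]=\Z[i]$ and
$\Z[\zeta_6]=\Z[\omega]$. For a Hermitian form $h$ on $\C^3$, let $\U(h)$ be
the group of matrices that preserve $h$. Then $\SU(h)$ is its subgroup of
determinant one and $\PU(h)$ is its quotient by the scalar matrices. For a ring
$R\subseteq\C$, we set $\U(h,R)=\U(h)\cap\GL_3(R)$ and
$\SU(h,R)=\SU(h)\cap\SL_3(R)$. For the form $|z_1|^2+|z_2|^2-|z_3|^2$, we write
$\SU(2,1)$ and $\SU(2,1;R)$. The groups $\SU(2,1;\Z[i])$ and
$\SU(2,1;\Z[\omega])$ are \emph{Picard modular groups}.

The \emph{subgroup membership problem} $\SUBMEM(G)$ for a group $G$ is the
following:
\begin{description}
\item[Given] Elements $g_1,\ldots,g_k,g\in G$.
\item[Question] Is $g\in\langle g_1,\ldots,g_k\rangle$?
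\end{description}
Matrices over a fixed number field are given by their entries. Elements of an
abstract finitely generated group are given as words in its generators.

\xparagraph{Bidirected systems and effects}
A \emph{system over $G$} has finitely many states and finitely many transitions
$q\xrightarrow{g}r$, where $q,r$ are states and $g\in G$. It is
\emph{bidirected} if $r\xrightarrow{g^{-1}}q$ is a transition whenever
$q\xrightarrow{g}r$ is. A \emph{run} is a path of transitions, and its
\emph{effect} is the product of their labels. We write $\Eff(q,r)\subseteq G$
for the set of effects of runs from $q$ to $r$. The following is shown for
graph groups in~\cite[Section~4]{GMZ}, and the argument works in every group.

\begin{lemma}[\cite{GMZ}]\label{lem:loops}
For every state $o$ of a bidirected system over $G$, the set $\Eff(o,o)$ is a
finitely generated subgroup of $G$. Generators can be computed from the system.
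\end{lemma}
\begin{proof}
Runs can be concatenated and reversed, so $\Eff(o,o)$ is a subgroup. For each
state $q$ reachable from $o$, pick some $c_q\in\Eff(o,q)$, with $c_o=1$. For
each transition $q\xrightarrow{g}r$ between such states, $c_q\,g\,c_r^{-1}$
belongs to $\Eff(o,o)$. The effect of any run from $o$ to $o$ is a telescoping
product of these finitely many elements.
\end{proof}

\subsection{Decidability Landscape for Subgroup Membership}

For a finite presentation $Q=\langle x_1,\ldots,x_m\mid r_1,\ldots,r_n\rangle$,
\emph{Mikhailova's subgroup} is
\[ M_Q=\{(p,q)\in F_m\times F_m\mid \text{$p=q$ in $Q$}\}. \]
Note that $(w,1)\in M_Q$ if and only if $w=1$ in $Q$, and that the index of
$M_Q$ is the order of $Q$.

\begin{theorem}[\cite{Mikhailova}]\label{thm:mikhailova}
The group $M_Q$ is generated by $\Delta_m$ and $(r_1,1),\ldots,(r_n,1)$.
\end{theorem}

Indeed, conjugating the $(r_j,1)$ by $\Delta_m$ yields generators for all pairs
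$(w,1)$ in $M_Q$, and $(p,q)=(pq^{-1},1)(q,q)$. We combine this with the
theorems of Novikov and Boone and of Adian and Rabin,
see~\cite[Chapter~IV]{LyndonSchupp}.

\begin{theorem}\label{thm:classical}
There is an $m\ge2$ for which the following hold.
\begin{enumerate}
\item Some finite presentation on $x_1,\ldots,x_m$ has an undecidable word
problem.
\item It is undecidable whether a given finite presentation on
$x_1,\ldots,x_m$ defines a finite group.
\end{enumerate}
\end{theorem}

In (2), the number of generators can be fixed because the Adian--Rabin
construction adds a fixed set of generators to a fixed group with undecidable
word problem. On the decidable side, we will use the following.

\begin{theorem}[\cite{FriedlWilton}]\label{thm:fw}
If $G$ is the fundamental group of a compact $3$-manifold, then $\SUBMEM(G)$ is
decidable.
\end{theorem}

\section{Main Results}\label{sec:results}

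Let $\bu$ be the column vector $(0,0,1)^{\mathsf T}$.

\begin{theorem}[Undecidability Theorem]\label{thm:main}
Let $R$ be $\Z[i]$ or $\Z[\omega]$, and let $\Lambda=\SU(2,1;R)\le\SL_3(R)$.
There is a finitely generated subgroup $H\le\Lambda$ such that the following
problems are undecidable:
\begin{enumerate}
\item Given $g\in\Lambda$, is $g\in H$?
\item Given $\bv\in R^3$, is there an $h\in H$ with $h\bu=\bv$?
\item Given two words in the generators of $H$, are they conjugate in $H$?
\end{enumerate}
Moreover, it is undecidable whether a given finite subset of $\Lambda$
generates a subgroup of finite index.
\end{theorem}

Part~(2) is a reachability problem for a fixed bidirected system with one
control state and three registers over $R$, which are updated by invertible
linear maps. From part~(1) and Theorem~\ref{thm:fw}, we obtain a dichotomy.

\begin{corollary}[Dichotomy for $\SUBMEM$]\label{cor:dichotomy}
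Let $R$ be $\Z[i]$ or $\Z[\omega]$. Then $\SUBMEM(\SL_n(R))$ is decidable if
and only if $n\le2$.
\end{corollary}

The Picard modular groups are not cocompact and contain unipotent matrices. Our
next result shows that undecidability does not depend on this.

\begin{theorem}\label{thm:unitary}
Each of the following groups has a finitely generated subgroup with undecidable
membership:
\begin{enumerate}
\item a cocompact lattice $\Gamma\le\SU(h)$ with $\Gamma\le\SL_3(\Z[\zeta_5])$,
for some $h$ of signature $(2,1)$;
\item the group $\SU(3)\cap\SL_3(\K)$, for some number field $\K$.
\end{enumerate}
\end{theorem}

In the language of quantum circuits, (2) says that there is a finite set of
gates on a single qutrit, closed under inverses, for which one cannot decide
whether a given gate can be synthesized exactly.

In order to state the lifting theorem, we need one definition. An
\emph{admissible pair} for a finitely generated group $\Gamma$ consists of
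homomorphisms $f\colon\Gamma\to T$ and $f'\colon\Gamma\to T'$ such that
\begin{enumerate}
\item[(A1)] the groups $T$ and $T'$ are large,
\item[(A2)] the image of $(f,f')\colon\Gamma\to T\times T'$ has finite index,
and
\item[(A3)] the kernel of $f$ is finitely generated.
\end{enumerate}

\begin{theorem}[Lifting Theorem]\label{thm:lifting}
Suppose $\Gamma$ has an admissible pair and let $m\ge2$. Then there are a
finite-index subgroup $\Gamma_0\le\Gamma$ and a surjective homomorphism
$\pi\colon\Gamma_0\to F_m\times F_m$ such that $\pi^{-1}(\Delta_m)$ is finitely
generated.
\end{theorem}

\xparagraph{Intuition on admissible pairs}
The simplest admissible pair consists of the two projections of
$F_2\times F_2$. In general, we think of $\Gamma$ as a twisted product with
base $T$ and finitely generated fiber $\ker f$. Condition (A2) says that $f'$
records a large amount of information about the fiber, and that this
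information is not affected by the twisting. Neither (A2) nor (A3) can be
dropped: A free group of finite rank has pairs satisfying (A1) and either one
of them, and it has decidable subgroup membership. Note that we do not require
the joint kernel $\ker f\cap\ker f'$ to be finitely generated.

We prove Theorem~\ref{thm:lifting} in Section~\ref{sec:lifting}, find
admissible pairs for matrix groups in Section~\ref{sec:pairs}, and derive the
undecidability results in Section~\ref{sec:undecidability}.

\section{Lifting the Diagonal}\label{sec:lifting}

In this section, we prove Theorem~\ref{thm:lifting}. We fix $m\ge2$ and write
$F=F_m$. Let $B$ be the free group on two further letters $s$ and $t$.

\xparagraph{Key ideas and outline}
We let $\Gamma$ act on configurations that consist of a control state and a
stored word $p\in F$. The base of $\Gamma$ edits the left end of $p$, and the
fiber edits the right end. The preimage of the diagonal will be the stabilizer
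of the initial configuration. For each stored word $p$ and each generator $y$
of the fiber, there is an evident transition: Write $p$ from the left, apply
$y$, and erase the result from the left. This yields infinitely many
transitions, and we have to show that finitely many suffice.

To this end, we take the first $m+1$ letters of $p$ and conjugate them into
$y$. This shortens the stored word, but it replaces $y$ by a possibly long
sequence of generators, and these may add letters at the right end. The
decisive point is the order of our choices. We first fix these sequences, of
which there are finitely many. Only then do we choose the finite control, and
we make it so large that none of the sequences adds more than $m$ letters.

\xparagraph{Normalizing the pair}
We begin by passing from large groups to free groups.

\begin{lemma}\label{lem:normal}
After replacing $\Gamma$ by a subgroup of finite index, there are a finitely
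generated normal subgroup $K\le\Gamma$ and homomorphisms
$\alpha\colon\Gamma\to F$, $\beta\colon\Gamma\to B$, and $L\colon F\to\Gamma$
such that for all $p\in F$,
\[ \alpha(K)=1,\qquad \beta(K)=B,\qquad \alpha(L(p))=p,\qquad \beta(L(p))=1. \]
\end{lemma}
\begin{proof}
By (A2), the image of $(f,f')$ meets each of the factors $T$ and $T'$ in a
subgroup of finite index. By (A1), it therefore contains a product
$T_0\times T_0'$ of finite-index subgroups that admit surjections
$\phi\colon T_0\to F$ and $\phi'\colon T_0'\to B$. We replace $\Gamma$ by the
preimage of $T_0\times T_0'$ and set $\alpha=\phi\circ f$ and
$\beta=\phi'\circ f'$. Let $K$ be the kernel of $f$ on the new $\Gamma$. It has
finite index in the old kernel, so it is finitely generated by (A3). Since
$(f,f')$ now maps onto $T_0\times T_0'$, we have $f'(K)=T_0'$ and thus
$\beta(K)=B$. For the same reason, we can pick for each $j$ an element $L(x_j)$
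with $\alpha(L(x_j))=x_j$ and $\beta(L(x_j))=1$.
\end{proof}

Fix a finite generating set $Y$ of $K$ that is closed under inverses. For each
$y\in Y$ and each $u\in F$ with $|u|=m+1$, the element $L(u)^{-1}yL(u)$ lies in
$K$. We fix one way of writing it as
\begin{equation}\label{eq:words}
L(u)^{-1}\,y\,L(u)=y_1\cdots y_n\qquad\text{with $y_1,\ldots,y_n\in Y$.}
\end{equation}
There are only finitely many pairs $(u,y)$. Hence, there is a number $D$ such
that for each of the words in~\eqref{eq:words}, we have
\begin{equation}\label{eq:D}
|\beta(y_1\cdots y_j)|\le D\qquad\text{for all $j\in[0,n]$.}
\end{equation}

\xparagraph{The finite control}
Since $B$ is residually finite, it has a normal subgroup $N$ of finite index at
least $m$ that contains no non-trivial element of length at most $D$. Our set
of control states is the finite group $V=B/N$, on which $B$ acts from the
right. We denote its identity by $o$.

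\begin{lemma}\label{lem:labels}
There is a map $\lambda\colon V\times B\to F$ with the following properties.
\begin{enumerate}
\item $\lambda(v,bb')=\lambda(v,b)\,\lambda(vb,b')$ for all $v\in V$ and
$b,b'\in B$.
\item For all $v\in V$ and $p\in F$, there is a $b\in B$ with $ob=v$ and
$\lambda(o,b)=p$.
\item If $|b|\le D$, then $|\lambda(v,b)|\le m$ for all $v\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the graph with vertex set $V$ and an edge from $v$ to $vs$ and one
from $v$ to $vt$, for each $v\in V$. It is connected and has $2|V|$ edges. If
we fix a spanning tree, then $|V|+1\ge m$ edges lie outside of it. We label $m$
of those with $x_1,\ldots,x_m$, and we label all other edges with $1$. A word
for $b\in B$ describes a path starting in $v$. Let $\lambda(v,b)$ be the
product of the labels along this path, where an edge that is crossed backwards
contributes the inverse of its label. This product depends only on $v$ and $b$,
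and (1) is immediate.

For (2), note that paths in the tree have label $1$. Going from $o$ through the
tree to the edge labeled $x_j$, crossing it, and returning through the tree
gives a closed path with label $x_j$. Thus, every $p\in F$ is the label of a
closed path at $o$. We append the tree path from $o$ to $v$.

For (3), consider the path of the reduced word for $b$. If it visited a vertex
twice, then a non-empty factor of this word would represent an element of $N$.
This is impossible if $|b|\le D$. Hence, the path crosses each edge at most
once, and only $m$ edges have a non-trivial label.
\end{proof}

For $g\in\Gamma$, we abbreviate $v\beta(g)$ to $vg$ and $\lambda(v,\beta(g))$
to $\lambda(v,g)$.

\xparagraph{Configurations}
A \emph{configuration} is a pair $(v,p)\in V\times F$. For $g\in\Gamma$, we
define
\begin{equation}\label{eq:action}
(v,p)\cdot g=\bigl(vg,\ \alpha(g)^{-1}\,p\,\lambda(v,g)\bigr).
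\end{equation}
By Lemma~\ref{lem:labels}(1), this is a right action of $\Gamma$. For $k\in K$
and $q\in F$, it specializes to
\begin{equation}\label{eq:special}
(v,p)\cdot k=(vk,\ p\,\lambda(v,k)),\qquad (v,p)\cdot L(q)=(v,\ q^{-1}p).
\end{equation}
Because of $\beta(K)=B$ and Lemma~\ref{lem:labels}(2), the subgroup $K$ alone
already acts transitively on the configurations.

We can now define the objects in Theorem~\ref{thm:lifting}. Let
$\Gamma_0=\beta^{-1}(N)=\{g\in\Gamma\mid og=o\}$, which has finite index, and
let
\[ \pi\colon\Gamma_0\to F\times F,\qquad \pi(g)=(\alpha(g),\lambda(o,g)). \]
By Lemma~\ref{lem:labels}(1), this is a homomorphism. It is surjective: We have
$\pi(L(p))=(p,1)$, and if $k\in K$ sends $(o,1)$ to $(o,p)$, then
$\pi(k)=(1,p)$. By~\eqref{eq:action}, the group
\[ E=\pi^{-1}(\Delta_m) \]
is exactly the stabilizer of the configuration $(o,1)$ in $\Gamma$. It remains
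to show that $E$ is finitely generated.

\xparagraph{The bidirected system}
For $v\in V$, $p\in F$, and $k\in K$, we set
\[ e(v,p,k)=L(p)^{-1}\;k\;L\bigl(p\,\lambda(v,k)\bigr)\in\Gamma. \]
These elements satisfy three identities.

\begin{lemma}\label{lem:identities}
For all $v\in V$, $p,u\in F$, and $k,k'\in K$, we have
\begin{align}
(v,1)\cdot e(v,p,k)&=(vk,1),\label{eq:sound}\\
e(v,p,kk')&=e(v,p,k)\;e\bigl(vk,\ p\,\lambda(v,k),\ k'\bigr),\label{eq:split}\\
e(v,up,k)&=e\bigl(v,\ p,\ L(u)^{-1}kL(u)\bigr).\label{eq:shift}
\end{align}
\end{lemma}
\begin{proof}
By~\eqref{eq:special}, the three factors of $e(v,p,k)$ send $(v,1)$
successively to $(v,p)$, to $(vk,p\,\lambda(v,k))$, and to $(vk,1)$. This
shows~\eqref{eq:sound}. On the right-hand side of~\eqref{eq:split}, the two
middle occurrences of $L$ cancel. What remains is
$L(p)^{-1}kk'L(p\,\lambda(v,k)\,\lambda(vk,k'))$, which is $e(v,p,kk')$ by
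Lemma~\ref{lem:labels}(1). For~\eqref{eq:shift}, note that $\beta(L(u))=1$
implies $\lambda(v,L(u)^{-1}kL(u))=\lambda(v,k)$. Hence, both sides are equal
to $L(p)^{-1}L(u)^{-1}\,k\,L(u)\,L(p\,\lambda(v,k))$.
\end{proof}

Let $\cA$ be the bidirected system over $\Gamma$ with state set $V$ and the
transitions
\[ v\xrightarrow{\;e(v,p,y)\;}vy\qquad
\text{for $v\in V$, $y\in Y$, and $p\in F$ with $|p|\le m$,} \]
together with their reverses. There are finitely many of them. The next lemma
says that the restriction $|p|\le m$ costs nothing.

\begin{lemma}\label{lem:simulation}
For all $v\in V$, $p\in F$, and $k\in K$, we have $e(v,p,k)\in\Eff(v,vk)$.
\end{lemma}
\begin{proof}
We first treat the case $k=y\in Y$, by induction on $|p|$ and simultaneously
for all $v$ and $y$. If $|p|\le m$, then $e(v,p,y)$ is the label of a
transition from $v$ to $vy$.

Otherwise, we split the reduced word for $p$ as $p=uq$ with $|u|=m+1$, so that
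$|q|=|p|-m-1$. Let $y_1\cdots y_n$ be the word chosen for $L(u)^{-1}yL(u)$
in~\eqref{eq:words}. For $j\in[0,n]$, we set
\[ v_j=v\,y_1\cdots y_j,\qquad q_j=q\,\lambda(v,y_1\cdots y_j). \]
Then $v_0=v$, and $v_n=vy$ because $\beta(L(u))=1$. Using~\eqref{eq:shift} and
then~\eqref{eq:split}, we obtain
\[ e(v,p,y)=e(v,q,y_1\cdots y_n)
=e(v_0,q_0,y_1)\,e(v_1,q_1,y_2)\cdots e(v_{n-1},q_{n-1},y_n). \]
By~\eqref{eq:D} and Lemma~\ref{lem:labels}(3), we have $|q_j|\le|q|+m<|p|$ for
every $j$. By induction, the $j$-th factor is thus the effect of a run from
$v_{j-1}$ to $v_j$. Concatenating these runs yields a run from $v$ to $vy$ with
effect $e(v,p,y)$.

For an arbitrary $k\in K$, we write $k$ as a product of elements of $Y$. Then
we apply~\eqref{eq:split} and concatenate runs in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
We claim that
\begin{equation}\label{eq:sandwich}
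E\cap K\ \subseteq\ \Eff(o,o)\ \subseteq\ E.
\end{equation}
By~\eqref{eq:sound}, the label of each transition from $v$ to $v'$ sends
$(v,1)$ to $(v',1)$, and this includes the reverse transitions. This proves the
second inclusion. For the first, let $k\in E\cap K$. Then $ok=o$ and
$\lambda(o,k)=1$ by~\eqref{eq:special}. Hence $k=e(o,1,k)$, which belongs to
$\Eff(o,o)$ by Lemma~\ref{lem:simulation}.

Now let $g_1,\ldots,g_r$ generate $\Gamma$. Since $K$ acts transitively on the
configurations, there are $k_1,\ldots,k_r\in K$ with $g_jk_j\in E$. The
elements $g_jk_j$ generate $\Gamma$ modulo $K$. Therefore, they generate $E$
together with $E\cap K$, and by~\eqref{eq:sandwich} also together with
$\Eff(o,o)$. The latter group is finitely generated by Lemma~\ref{lem:loops},
and thus so is $E$.
\end{proof}

\begin{example}
Let $\Gamma=F\times B$, with $K=1\times B$ and $L(p)=(p,1)$. Here $L(F)$
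commutes with $K$, so $e(v,p,y)=(\lambda(v,y),\beta(y))$ does not depend on
$p$. The system $\cA$ just copies the labels that it reads in the second
coordinate into the first. This is the situation of Mikhailova's proof. In
general, the transitions with $1\le|p|\le m$ compensate for the failure of
$L(F)$ and $K$ to commute.
\end{example}

\section{Admissible Pairs in Dimension Three}\label{sec:pairs}

We now find groups of $3\times3$ matrices to which Theorem~\ref{thm:lifting}
applies.

\begin{proposition}\label{prop:pairs}
The following groups have an admissible pair:
\begin{enumerate}
\item a finite-index subgroup of $\SU(2,1;R)$, for $R=\Z[i]$ and for
$R=\Z[\omega]$;
\item a cocompact lattice $\Gamma\le\SU(h)$ with $\Gamma\le\SL_3(\Z[\zeta_5])$,
where $h$ is a Hermitian form over $\Q(\zeta_5)$ of signature $(2,1)$ that has
a definite Galois conjugate.
\end{enumerate}
\end{proposition}

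\xparagraph{Five points on the sphere}
Let $\cM$ be the space of five distinct numbered points on the Riemann sphere,
up to M\"obius transformations. We move the points $3,4,5$ to $0,1,\infty$ and
denote the positions of the other two by $z_1,z_2$. With
$C=\C\setminus\{0,1\}$, we then have
\[ \cM=\{(z_1,z_2)\in C\times C\mid z_1\ne z_2\}. \]
Let $P=\pi_1(\cM)$. For $i\ne j$, let $\tau_{ij}\in P$ be a loop along which
the points $i$ and $j$ come close to each other, make one full positive turn
around each other, and return. It is well-defined up to conjugacy. Moreover, we
have
\[ \pi_1(C)=\langle\gamma_3,\gamma_4,\gamma_5\mid\gamma_3\gamma_4\gamma_5\rangle, \]
where $\gamma_j$ is a loop around the position of the point $j$. The
coordinates $z_1$ and $z_2$ induce the \emph{forgetful maps}
$\varphi_1,\varphi_2\colon P\to\pi_1(C)$. We recall their standard properties.

\begin{lemma}\label{lem:forget}
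\begin{enumerate}
\item Both $\varphi_1$ and $\varphi_2$ are surjective. The kernel of
$\varphi_1$ is finitely generated, and $\varphi_2$ maps it onto $\pi_1(C)$.
\item Let $\{a,b\}=\{1,2\}$ and $\{j,k,l\}=\{3,4,5\}$. Then
$\varphi_a(\tau_{aj})$ and $\varphi_a(\tau_{kl})$ are conjugate to $\gamma_j$,
and $\varphi_a(\tau_{bj})=\varphi_a(\tau_{12})=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinate $z_1$ makes $\cM$ a fiber bundle over $C$ with connected fiber
$C\setminus\{z_1\}$. By the homotopy exact sequence, $\varphi_1$ is surjective
and its kernel is the image of the finitely generated group
$\pi_1(C\setminus\{z_1\})$. On the fiber, the coordinate $z_2$ is the inclusion
$C\setminus\{z_1\}\subseteq C$, which is surjective on fundamental groups. This
shows (1).

For (2), we can realize $\tau_{aj}$ by letting $z_a$ circle the point $j$ while
$z_b$ stays fixed. We can realize $\tau_{12}$ by letting $z_b$ circle $z_a$
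while $z_a$ stays fixed. For $\tau_{kl}$, we may assume by symmetry that
$j=5$. Place the points $3,4,5$ at $0,\varepsilon,\infty$, keep the points $1$
and $2$ at fixed positions $w_1$ and $w_2$, and let $\varepsilon$ run through a
small circle around $0$. In normalized coordinates, we have
$z_a=w_a/\varepsilon$, which circles $\infty$ once.
\end{proof}

\xparagraph{The lattices of Deligne and Mostow}
Let $d\in\{4,5,6\}$ and let $\mu_1,\ldots,\mu_5\in(0,1)$ be multiples of $1/d$
whose sum is $2$. We only consider such \emph{weights} where $\mu_i+\mu_j\le1$
for all $i\ne j$, and we set $k_{ij}=(1-\mu_i-\mu_j)^{-1}$. Thus,
$k_{ij}=\infty$ if $\mu_i+\mu_j=1$. We use the following part of the results
in~\cite{DM}, see in particular Theorems~10.19 and~11.4 and Section~12 there.
Thurston~\cite{Thurston} gives a geometric account.

\begin{theorem}[\cite{DM}]\label{thm:dm}
Suppose that every finite $k_{ij}$ is an integer. Then there are a Hermitian
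form $h$ over $\Q(\zeta_d)$ of signature $(2,1)$ and a homomorphism
$\theta\colon P\to\PU(h)$ such that:
\begin{enumerate}
\item The group $\theta(P)$ is a lattice in $\PU(h)$ and is contained in the
image of $\U(h,\Z[\zeta_d])$. It is cocompact if all $k_{ij}$ are finite.
\item The kernel of $\theta$ is the normal closure of the elements
$\tau_{ij}^{k_{ij}}$ with $k_{ij}<\infty$.
\item If $r$ is coprime to $d$ and the fractional parts of
$r\mu_1,\ldots,r\mu_5$ sum to $1$, then the automorphism
$\zeta_d\mapsto\zeta_d^r$ takes $h$ to a definite form.
\end{enumerate}
\end{theorem}

Part~(2) is the group-theoretic form of the uniformization theorem
of~\cite{DM}. That theorem identifies the covering of $\cM$ that belongs to
$\ker\theta$ with the complex ball, minus a locally finite union of complex
lines. These lines lie over the collision loci with $k_{ij}<\infty$, with
ramification index $k_{ij}$. Since the ball is simply connected, small loops
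around the lines normally generate $\ker\theta$.

\begin{table}[t]
\centering
\begin{tabular}{c|c|c|c|c}
$d$ & $(d\mu_1,\ldots,d\mu_5)$ & $k_{12}$ & $(k_{13},k_{14},k_{15})$ &
$(k_{45},k_{35},k_{34})$\\\hline
$4$ & $(1,1,2,2,2)$ & $2$ & $(4,4,4)$ & $(\infty,\infty,\infty)$\\
$6$ & $(2,2,2,3,3)$ & $3$ & $(3,6,6)$ & $(\infty,6,6)$\\
$5$ & $(2,2,2,2,2)$ & $5$ & $(5,5,5)$ & $(5,5,5)$
\end{tabular}
\caption{Three choices of weights. In each row, $\mu_1=\mu_2$ and hence
$k_{2j}=k_{1j}$ for $j\in\{3,4,5\}$.}\label{tab:weights}
\end{table}

\xparagraph{Maps to triangle groups}
We apply Theorem~\ref{thm:dm} to the weights in Table~\ref{tab:weights}.

\begin{lemma}\label{lem:dm-pair}
For each row of Table~\ref{tab:weights}, the group $\theta(P)$ has an
admissible pair.
\end{lemma}
\begin{proof}
Let $J$ be the normal closure of
$\gamma_3^{k_{13}},\gamma_4^{k_{14}},\gamma_5^{k_{15}}$ in $\pi_1(C)$, and let
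$T=\pi_1(C)/J$. This is the triangle group of type $(4,4,4)$, $(3,6,6)$, or
$(5,5,5)$. In each case, the reciprocals of the three numbers sum to less than
$1$. Hence, $T$ is a cocompact Fuchsian group. It has a finite-index subgroup
that is the fundamental group of a closed orientable surface of genus at least
two, and so it is large.

We claim that $\varphi_a(\ker\theta)=J$ for $a\in\{1,2\}$. Since $\varphi_a$ is
surjective, Theorem~\ref{thm:dm}(2) shows that $\varphi_a(\ker\theta)$ is the
normal closure of the images of the $\tau_{ij}^{k_{ij}}$. By
Lemma~\ref{lem:forget}(2), the non-trivial images are, up to conjugacy, the
elements
\[ \gamma_j^{k_{aj}}\qquad\text{and}\qquad
\gamma_j^{k_{kl}}\ \text{ if $k_{kl}<\infty$,} \]
where $\{j,k,l\}=\{3,4,5\}$. Table~\ref{tab:weights} shows that
$k_{aj}=k_{1j}$, and that $k_{kl}$ is either $\infty$ or equal to $k_{1j}$.
This proves the claim.

Consequently, $\varphi_1$ and $\varphi_2$ induce surjections
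$f,f'\colon\theta(P)\to T$. The claim also gives
$\varphi_1^{-1}(J)=\ker\varphi_1\cdot\ker\theta$, and thus
\[ \ker f=\theta(\varphi_1^{-1}(J))=\theta(\ker\varphi_1). \]
By Lemma~\ref{lem:forget}(1), this group is finitely generated and $f'$ maps it
onto $T$. Since $f$ is surjective, it follows that $(f,f')$ maps onto
$T\times T$. Hence, (A1), (A2), and (A3) hold.
\end{proof}

Proposition~\ref{prop:pairs} follows from Lemma~\ref{lem:dm-pair} by passing
from projective transformations to matrices and, for $d=4$ and $d=6$, from $h$
to the standard form. These steps only involve finite kernels and finite
indices. We carry them out in Appendix~\ref{app:pairs}.

Lemma~\ref{lem:forget}(1) also shows that $(\varphi_1,\varphi_2)$ is an
admissible pair for $P$, the pure mapping class group of the five-punctured
sphere. For this group, undecidability is already known from the work of
Kazachkov~\cite{Kazachkov}. What matters here is that the pair survives in the
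quotients $\theta(P)$.

\section{Undecidability}\label{sec:undecidability}

We now prove the remaining results of Section~\ref{sec:results}. Let $m$ be as
in Theorem~\ref{thm:classical}. Suppose that $\Gamma$ has an admissible pair,
and let $\pi\colon\Gamma_0\to F_m\times F_m$ be given by
Theorem~\ref{thm:lifting}. We fix a finite generating set $S$ of
$\pi^{-1}(\Delta_m)$ and a homomorphism $L\colon F_m\to\Gamma_0$ with
$\pi(L(p))=(p,1)$. These are finitely many group elements, and they do not
depend on the input of any reduction below. For a presentation
$Q=\langle x_1,\ldots,x_m\mid r_1,\ldots,r_n\rangle$, we define
\[ H_Q=\langle S,\ L(r_1),\ldots,L(r_n)\rangle. \]

\begin{lemma}\label{lem:HQ}
We have $H_Q=\pi^{-1}(M_Q)$. In particular:
\begin{enumerate}
\item For $w\in F_m$, we have $L(w)\in H_Q$ if and only if $w=1$ in $Q$.
\item The index of $H_Q$ in $\Gamma_0$ is the order of $Q$.
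\end{enumerate}
\end{lemma}
\begin{proof}
The group $H_Q$ contains $\pi^{-1}(\Delta_m)$ and hence $\ker\pi$. Its image
under $\pi$ is generated by $\Delta_m$ and the pairs $(r_j,1)$, so it equals
$M_Q$ by Theorem~\ref{thm:mikhailova}. Statements (1) and (2) follow from the
corresponding properties of $M_Q$, since $\pi$ is surjective.
\end{proof}

Taking for $Q$ a presentation with undecidable word problem, we obtain the
following.

\begin{corollary}\label{cor:general}
Every group with an admissible pair has a finitely generated subgroup with
undecidable membership.
\end{corollary}

For the conjugacy problem, we need an element of $\ker\pi$ with a small
centralizer. The following lemma is a standard consequence of negative
curvature and is proved in Appendix~\ref{app:undecidability}.

\begin{lemma}\label{lem:centralizer}
Let $\Gamma_0\le\SU(2,1)$ be a lattice and let
$\pi\colon\Gamma_0\to F_m\times F_m$ be a surjective homomorphism, with
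$m\ge2$. Then there is a $z\in\ker\pi$ whose centralizer in $\Gamma_0$ is
contained in $\ker\pi$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply the above to the group $\Gamma$ from Proposition~\ref{prop:pairs}(1).
Then $\Gamma_0$ has finite index in $\Lambda$, which is a lattice in
$\SU(2,1)$. Fix a presentation $Q$ with undecidable word problem and let
$H=H_Q$. Given $w\in F_m$, we can compute the matrix $g=L(w)\in\Gamma_0$. By
Lemma~\ref{lem:HQ}(1), it is undecidable whether $g\in H$. This proves (1).

\emph{Orbits.} A matrix in $\Lambda$ that fixes $\bu$ preserves the plane
$z_3=0$, on which the form is positive definite. Its entries are therefore
bounded. Since $R$ is discrete in $\C$, the stabilizer of $\bu$ in $\Gamma_0$
is finite. As $F_m\times F_m$ is torsion-free, this stabilizer is contained in
$\ker\pi\subseteq H$. Now if $h\bu=g\bu$ with $h\in H$, then $h^{-1}g$ lies in
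the stabilizer, and so $g\in H$. Hence, $g\bu\in H\bu$ if and only if $g\in H$.
This proves (2).

\emph{Conjugacy.} We argue as Baumslag, Miller, and Short~\cite{BMS} do for the
Rips construction. Let $z$ be given by Lemma~\ref{lem:centralizer}. Both $z$
and $gzg^{-1}$ lie in $\ker\pi\subseteq H$. Thus, we can find words for them in
the generators of $H$ by enumeration. If $hzh^{-1}=gzg^{-1}$ with $h\in H$,
then $h^{-1}g$ centralizes $z$, and so $g\in H$. Hence, $z$ and $gzg^{-1}$ are
conjugate in $H$ if and only if $g\in H$. This proves (3).

\emph{Finite index.} Given any finite presentation $Q'$ on $x_1,\ldots,x_m$, we
can compute the generators of $H_{Q'}$. By Lemma~\ref{lem:HQ}(2), they generate
a finite-index subgroup of $\Lambda$ if and only if $Q'$ is finite. This is
undecidable by Theorem~\ref{thm:classical}(2).
\end{proof}

For $n\ge3$, the group $\SL_n(R)$ contains $\SL_3(R)$. This proves the
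undecidable half of Corollary~\ref{cor:dichotomy}. The decidable half is a
direct consequence of Theorem~\ref{thm:fw}, see
Appendix~\ref{app:undecidability}.

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
Part~(1) follows from Proposition~\ref{prop:pairs}(2) and
Corollary~\ref{cor:general}. For (2), let $\sigma$ be an automorphism of
$\Q(\zeta_5)$ that takes $h$ to a definite form. Since $\sigma$ commutes with
complex conjugation, applying it to all matrix entries embeds $\Gamma$ into
$\SU(\sigma(h))$. The Gram--Schmidt process yields an orthonormal basis for
$\sigma(h)$ or $-\sigma(h)$ with coordinates in some number field
$\K\supseteq\Q(\zeta_5)$. In this basis, we obtain a computable embedding of
$\Gamma$ into $\SU(3)\cap\SL_3(\K)$, and we take the image of the subgroup
from~(1).
\end{proof}

\appendix

\section{Additional material for Section~\ref{sec:pairs}}\label{app:pairs}

\begin{lemma}\label{lem:commensurable}
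Let $\iota\colon\Gamma'\to\Gamma$ be a homomorphism with finite kernel whose
image has finite index. If $\Gamma$ has an admissible pair, then so does
$\Gamma'$.
\end{lemma}
\begin{proof}
Let $(f,f')$ be admissible for $\Gamma$ and consider
$(f\circ\iota,f'\circ\iota)$. Conditions (A1) and (A2) are clear. Up to the
finite group $\ker\iota$, the groups $\Gamma'$ and $\ker(f\circ\iota)$ are
finite-index subgroups of $\Gamma$ and of $\ker f$, respectively. Hence, both
are finitely generated.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Fix a row of Table~\ref{tab:weights}, let $R=\Z[\zeta_d]$, and let $h$ and
$\theta$ be as in Theorem~\ref{thm:dm}. If $z\in R$ satisfies $z\bar z=1$, then
all Galois conjugates of $z$ have absolute value $1$. By Kronecker's theorem,
$z$ is then one of the finitely many roots of unity in $R$. This applies to the
scalar matrices in $\U(h,R)$ and to the determinants of all matrices in
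$\U(h,R)$. Therefore, the map $\U(h,R)\to\PU(h)$ has finite kernel, and
$\SU(h,R)$ has finite index in $\U(h,R)$.

Let $\Gamma$ be the preimage of $\theta(P)$ in $\SU(h,R)$. By
Theorem~\ref{thm:dm}(1), the map $\Gamma\to\theta(P)$ has finite kernel and its
image has finite index. Thus, $\Gamma$ is a lattice in $\SU(h)$, and it has an
admissible pair by Lemmas~\ref{lem:dm-pair} and~\ref{lem:commensurable}.

If $d=5$, then all $k_{ij}$ are finite, so $\Gamma$ is cocompact. For $r=3$,
each $r\mu_j$ has fractional part $1/5$. By Theorem~\ref{thm:dm}(3), the form
$h$ has a definite Galois conjugate. This proves (2).

If $d\in\{4,6\}$, then $R$ is discrete in $\C$. Hence, $\SU(h,R)$ is a discrete
group containing the lattice $\Gamma$, and so $\Gamma$ has finite index in it.
By Landherr's theorem~\cite{Landherr}, non-degenerate Hermitian forms over an
imaginary quadratic field are classified by their dimension, their signature,
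and their determinant modulo norms. Let $c=-\det h$, which is a positive
rational number. The form $ch$ has signature $(2,1)$ and determinant $-c^4$,
and $c^4$ is a norm. Thus, $ch$ is equivalent to $|z_1|^2+|z_2|^2-|z_3|^2$,
which means that $g\,\SU(h)\,g^{-1}=\SU(2,1)$ for some
$g\in\GL_3(\Q(\zeta_d))$. The groups $g\,\SL_3(R)\,g^{-1}$ and $\SL_3(R)$ are
commensurable, since each contains a congruence subgroup of the other.
Therefore, $g\Gamma g^{-1}\cap\SU(2,1;R)$ has finite index both in
$g\Gamma g^{-1}$ and in $\SU(2,1;R)$. It has an admissible pair by
Lemma~\ref{lem:commensurable}. This proves (1).
\end{proof}

\section{Additional material for Section~\ref{sec:undecidability}}
\label{app:undecidability}

\begin{proof}[Proof of Lemma~\ref{lem:centralizer}]
We use two standard facts about the action of $\Gamma_0$ on the complex
hyperbolic plane. First, every infinite normal subgroup of $\Gamma_0$ has the
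whole boundary sphere as its limit set, and therefore contains a loxodromic
element. Second, if $z\in\Gamma_0$ is loxodromic, then its centralizer acts
properly on the axis of $z$, and therefore contains $\langle z\rangle$ with
finite index.

We claim that $\ker\pi$ is infinite. Suppose not, and pick a loxodromic element
$z$ in the infinite normal subgroup $\pi^{-1}(F_m\times1)$. All conjugates of
$z$ by elements of $\pi^{-1}(1\times F_m)$ lie in the finite set $z\ker\pi$.
Hence, a finite-index subgroup of $\pi^{-1}(1\times F_m)$ centralizes $z$. This
subgroup maps onto a non-abelian free group, which contradicts the second fact.

Thus, $\ker\pi$ contains a loxodromic element $z$. By the second fact, the
centralizer of $z$ has finite image under $\pi$. This image is trivial, because
$F_m\times F_m$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
It remains to show decidability for $n=2$. Let $G$ be the kernel of the
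reduction $\SL_2(R)\to\SL_2(R/3R)$, which we denote by $g\mapsto\bar g$. By
Minkowski's lemma, $G$ is torsion-free. It is a lattice in $\SL_2(\C)$ and
hence the fundamental group of a hyperbolic $3$-manifold of finite volume. Such
a manifold is the interior of a compact one. Since matrices in $G$ can be
converted into words by enumeration, $\SUBMEM(G)$ is decidable by
Theorem~\ref{thm:fw}.

Given $g_1,\ldots,g_k,g\in\SL_2(R)$, let $H=\langle g_1,\ldots,g_k\rangle$.
Consider the bidirected system whose states are the elements of the finite
group $\SL_2(R/3R)$, with the transitions $q\xrightarrow{g_j}q\bar g_j$ and
their reverses. Then $\Eff(1,1)=H\cap G$, and we can compute generators of this
group by Lemma~\ref{lem:loops}. If there is no run from $1$ to $\bar g$, then
$g\notin H$. Otherwise, let $c\in H$ be the effect of such a run. Then
$gc^{-1}\in G$, and we have $g\in H$ if and only if $gc^{-1}\in H\cap G$. This
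is an instance of $\SUBMEM(G)$.
\end{proof}

\end{document}
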